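\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\C}{\mathbf{C}}
\newcommand{\R}{\mathbf{R}}
\newcommand{\Q}{\mathbf{Q}}
\newcommand{\D}{\mathbf{D}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fk}{\mathfrak{k}}
\newcommand{\fs}{\mathfrak{s}}
\newcommand{\fu}{\mathfrak{u}}
\newcommand{\fsl}{\mathfrak{sl}}
\newcommand{\PV}{\mathrm{PV}}
\newcommand{\ctr}{\mathbin{\lrcorner}}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\td}{td}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\id}{id}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\GL}{GL}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
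\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\begin{document}

\title[The Hochschild structure in degree two]{The Hochschild structure in degree two:\\ derived invariance of deformation spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the Hochschild structures of two derived equivalent smooth projective complex varieties can be identified in a way that respects the Hochschild--Kostant--Rosenberg decomposition of $HH^1$ and $HH^2$, and that lifts to Hochschild cochains. It follows, in every dimension, that derived equivalent varieties have
\begin{itemize}
\item[--] isomorphic Kuranishi spaces;
\item[--] the same numbers $h^1(T)$ and $h^0(\wedge^2T)$;
\item[--] linearly isomorphic cones of Poisson structures.
\end{itemize}
\end{abstract}

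\maketitle
\tableofcontents

\section{Introduction}

\subsection{}
The Hochschild structure of a smooth projective variety $X$ is made up of the graded ring $HH^*(X)$, the graded module $HH_*(X)$, and the Mukai pairing on the latter. C\u ald\u araru proved that a Fourier--Mukai equivalence $\Phi:\D(X)\to\D(Y)$ induces an isomorphism of these structures \cite[Theorem 8.1]{Cal}.

The link between this structure and the geometry of $X$ is the Hochschild--Kostant--Rosenberg (HKR) decomposition
\[ HH^k(X)=\bigoplus_{p+q=k}H^q(X,\wedge^pT_X), \]
which $\Phi$ usually does not respect. In degree two we have
\[ HH^2(X)=H^2(X,\cO_X)\oplus H^1(X,T_X)\oplus H^0(X,\wedge^2T_X), \]
and the summands describe gerby, classical and noncommutative deformations. Toda \cite{TodDef} showed that $\Phi$ extends to the first order deformations that it matches. A classical deformation of $X$, however, may be matched with a noncommutative deformation of $Y$. For example, if $A$ is an abelian variety, the Poincar\'e equivalence between $A\times\mathbf P^1$ and $\hat A\times\mathbf P^1$ takes the classical deformations in $H^1(\cO_A)\otimes H^0(T_{\mathbf P^1})$ to bivector fields. Thus the invariance of the Hochschild structure does not by itself compare the deformations of $X$ and $Y$ as complex manifolds.

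\subsection{}
Our main result is that the isomorphism can always be corrected.

\medskip\noindent
{\bf Theorem~\ref{thm:main}.}
{\em Let $X$ and $Y$ be derived equivalent smooth projective complex varieties. There is an isomorphism of Hochschild structures
\[ \Theta:(HH^*(X),HH_*(X))\to(HH^*(Y),HH_*(Y)) \]
which maps $H^q(X,\wedge^pT_X)$ onto $H^q(Y,\wedge^pT_Y)$ whenever $p+q\le2$, and whose action on $HH^*$ is induced by an $L_\infty$-quasi-isomorphism.}

\medskip\noindent
Its principal consequence makes no reference to Hochschild theory.

\medskip\noindent
{\bf Theorem~\ref{thm:def}.}
{\em Derived equivalent smooth projective complex varieties have isomorphic Kuranishi spaces, as germs of possibly non-reduced analytic spaces.}

\medskip\noindent
In particular rigidity, unobstructedness and the number of moduli are derived invariants. So is the existence of a Poisson structure of given generic rank (Corollary~\ref{cor:poisson}).

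\subsection{}
Earlier work on the individual HKR summands has concentrated on their dimensions, and mostly on the Hodge numbers. Popa and Schnell \cite{PS} proved that $h^1(\cO)$ and $h^0(T)$ are derived invariants. Abuaf \cite{Ab1} treated $H^*(\cO)$ in dimension at most four, by twisting with line bundles and using the Hodge--Riemann relations. Signatures of the Mukai pairing then gave all the Hodge numbers of fourfolds \cite{Ant}, as well as $h^{n-2,0}$ and $h^{n-1,1}$ in dimension $n$ \cite{Ab2}. When the canonical bundle is trivial, these last two numbers give the dimensions of the summands of $HH^2$. The invariance of $h^{2,0}$ is the subject of the recent preprint \cite{Ab3}; we do not use that work, and we claim no priority for this number. As far as we know, Theorems~\ref{thm:main} and~\ref{thm:def} are new.

\subsection{}
The proof runs as follows. Section~\ref{sec:prel} collects background and defines \emph{transverse} equivalences. In Section~\ref{sec:cy} we show that, when the canonical bundle is torsion, any equivalence becomes transverse after twisting by a high power of an ample line bundle. We use the Lie algebra generated by the Lefschetz triples of the two varieties. Such algebras go back to Looijenga--Lunts \cite{LL} and Verbitsky, and were applied to derived equivalences of symplectic varieties by Taelman \cite{Tae} and Leijnse \cite{Lei}. The point here is that the nilpotence of bivectors forces this algebra to act on $HH^1\oplus HH^2$ through an algebra of Hermitian type.

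In Section~\ref{sec:fib} we show that an arbitrary equivalence is, over an open set, a family of equivalences between varieties with torsion canonical bundle. This combines Campana's quotient construction (\cite{Cam}, \cite[IV.4]{Kol}) with restriction of kernels to fibres, in the manner of Toda \cite{TodCan} and Lieblich--Olsson \cite{LO}. Section~\ref{sec:trans} passes from the fibres to the total space. In Section~\ref{sec:inv} we deduce that the two HKR gradings of $HH^1\oplus HH^2$ are conjugate, which gives the theorems.

\subsection{}
One would like $\Theta$ to respect the HKR decompositions in all degrees. That would imply the conjectured derived invariance of the Hodge numbers, and we do not prove it. Degree three would already give the invariance of $h^{3,0}$, one of the two numbers left undecided in \cite{Ab2} for sixfolds with trivial canonical bundle. We also note that $\Theta$ depends on choices, and that we do not treat the twisted spaces, orbifolds and non-projective manifolds allowed in \cite{Cal}.

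\medskip\noindent
\textbf{Conventions.} We work over $\C$. Varieties are connected, and they are smooth and projective unless the context says otherwise. We write $\D(X)$ for the bounded derived category of coherent sheaves. All functors are derived. Equivalences are exact and $\C$-linear, so they are integral transforms \cite{Orl}. An isomorphism between integral transforms always means an isomorphism of kernels. Standard facts about such transforms are taken from \cite{Huy}.

\section{Preliminaries}\label{sec:prel}

We recall the geometric description of the Hochschild structure and its behavior under morphisms.

\subsection{}\label{ss:facts}
Let $I$ be the HKR isomorphism from $\bigoplus H^q(X,\wedge^pT_X)$ to $HH^*(X)=\Ext^*_{X\times X}(\cO_\Delta,\cO_\Delta)$. We always identify these two spaces by the corrected map $\xi\mapsto I(\td_X^{1/2}\ctr\xi)$. Likewise we identify $HH_*(X)$ with $H^*(X,\C)=\bigoplus H^{p,q}(X)$ by the HKR map followed by multiplication by $\td_X^{1/2}$. Powers of $2\pi i$ are normalized so that Chern classes are rational. We use the following results.

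\begin{itemize}
\item[(H1)] The product of $HH^*(X)$ is the wedge product, and its action on $HH_*(X)$ is contraction \cite{CV,CRV}.

\item[(H2)] An integral transform with kernel $\cE$ acts on $HH_*$ by the correspondence $\ch(\cE)\td^{1/2}_{X\times Y}$ \cite[Theorem 1.2]{MS}. An equivalence $\Phi$ induces a ring isomorphism on $HH^*$, also written $\Phi$, and an isometry $\Phi_*$ on $HH_*$, with $\Phi_*(\xi\cdot a)=\Phi(\xi)\cdot\Phi_*(a)$ \cite[Theorem 8.1]{Cal}.

\item[(H3)] The Mukai pairing is $\langle a,b\rangle=\int_X\varepsilon(a)\,b\,e^{c_1(X)/2}$, where $\varepsilon$ acts on each $H^{p,q}$ by a universal nonzero scalar \cite{Ram}.

\item[(H4)] Let $\PV_X$ be the Dolbeault dg Lie algebra of polyvector fields, with the Schouten bracket and with $A^{0,q}(\wedge^pT_X)$ in degree $p+q-1$. It is a model for Hochschild cochains, and the action of an equivalence on $HH^*$ is induced by an $L_\infty$-quasi-isomorphism $\PV_X\to\PV_Y$.
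\end{itemize}
Statement (H4) combines Kontsevich formality with a theorem of Keller; see Appendix~\ref{app}.

Contraction with $c_1(X)$ is zero on $H^*(X,\wedge^*T_X)$, because the divergence operators of local volume forms provide a null-homotopy. Hence, in degrees at most two, the Todd correction affects only bivectors. A bivector $\pi$ is identified with
\begin{equation}\label{eq:todd}
I(\pi)+I(\tau_X\ctr\pi),\qquad \tau_X\ctr\pi\in H^2(X,\cO_X),
\end{equation}
where $\tau_X$ is the $(2,2)$-component of $\td_X^{1/2}$.

\subsection{}\label{ss:action}
A class $\xi\in HH^k(X)$ acts on each $A\in\D(X)$ by an element of $\Ext^k(A,A)$. On a skyscraper $\cO_x$ it acts, up to a universal nonzero constant, by the value at $x$ of its component in $H^0(\wedge^kT_X)$. A class in $HH^1(X)$ acts on $\cO_X$ by its component in $H^1(\cO_X)$.

Tensoring with a line bundle acts trivially on the local Ext sheaves of $\cO_\Delta$. It therefore fixes $H^k(\cO_X)\subset HH^k(X)$, and it does not change the component of a class in $H^0(\wedge^kT_X)$.

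\subsection{}\label{ss:morph}
Let $u:Z\to X$ be a morphism of smooth quasi-projective varieties, with graph $\Gamma$. Put $HH^*(u)=\Ext^*_{Z\times X}(\cO_\Gamma,\cO_\Gamma)$. The sheaf $\cO_\Gamma$ is the kernel of both $u_*$ and $u^*$. It equals $(u\times\id)^*\cO_{\Delta_X}$ and also $(\id\times u)_*\cO_{\Delta_Z}$, so there are maps
\[ HH^*(X)\xrightarrow{\ r\ }HH^*(u)\xleftarrow{\ s\ }HH^*(Z). \]
The HKR map on bar complexes is natural in the variety. It thus identifies $HH^*(u)$ with $\bigoplus H^q(Z,u^*\!\wedge^pT_X)$ in such a way that $r\circ I$ is pull-back and $s\circ I$ is induced by $du$.

If $\Phi$ and $\Psi$ are equivalences with $\Phi\circ u_*\cong u'_*\circ\Psi$, we get an isomorphism $HH^*(u)\cong HH^*(u')$. It is compatible with $\Phi$ through $r$ and with $\Psi$ through $s$.

\subsection{}\label{ss:ss}
Let $i:F\to X$ be a closed embedding with trivial normal bundle $N\otimes\cO_F$, where $N$ is a vector space. The kernel $\cK=(i\times i)^*\cO_{\Delta_X}$ of $i^*i_*$ has cohomology sheaves $\mathcal H^{-q}(\cK)=\cO_{\Delta_F}\otimes\wedge^qN^\vee$. By adjunction $HH^*(i)=\Ext^*(\cK,\cO_{\Delta_F})$. Truncating $\cK$ gives spectral sequences
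\begin{align}
E_2^{p,q}&=HH^p(F)\otimes\wedge^qN\ \Longrightarrow\ HH^{p+q}(i),\label{eq:ss1}\\
E_2^{p,q}&=\Ext^p_F(A,A')\otimes\wedge^qN\ \Longrightarrow\ \Ext_X^{p+q}(i_*A,i_*A')\label{eq:ss2}
\end{align}
for $A,A'\in\D(F)$. We write $W_0\subset W_1\subset\cdots$ for the filtration of the abutment by $q$. In \eqref{eq:ss1}, $W_0$ is the image of $s$. Acting on $A$ maps \eqref{eq:ss1} to \eqref{eq:ss2} with $A'=A$.

For $A=A'=\cO_x$, the sequence \eqref{eq:ss2} degenerates, and $W_q$ is the image of $\wedge^{k-q}T_xF\otimes\wedge^qT_xX$ in $\wedge^kT_xX$. In \eqref{eq:ss1}, and in \eqref{eq:ss2} for sheaves, no differential enters the terms with $p\le1$.

Suppose that $\Phi\circ i_*\cong i'_*\circ\Psi$, where $\Phi,\Psi$ are equivalences and $i':F'\to Y$ is a second embedding of this kind. Conjugation by $\Psi$ is an equivalence $\D(F\times F)\to\D(F'\times F')$. It takes $\cO_{\Delta_F}$ to $\cO_{\Delta_{F'}}$ and $\cK$ to $\cK'$. The cohomology sheaves of $\cK$ are sums of copies of $\cO_{\Delta_F}$, so it also takes the truncations of $\cK$ to those of $\cK'$. Hence $HH^*(i)\cong HH^*(i')$ comes from an isomorphism of the spectral sequences \eqref{eq:ss1}. On $E_2^{p,q}$ this is the tensor product of $\Psi$ with an isomorphism $\wedge^qN\cong\wedge^qN'$.

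\begin{definition}
An equivalence $\Phi:\D(X)\to\D(Y)$ is \emph{transverse} if, for $k=1,2$, both of the following maps are injective:
\begin{align*}
a_k&:H^k(\cO_X)\hookrightarrow HH^k(X)\xrightarrow{\ \Phi\ }HH^k(Y)\twoheadrightarrow H^k(\cO_Y),\\
b_k&:H^0(\wedge^kT_Y)\hookrightarrow HH^k(Y)\xrightarrow{\Phi^{-1}}HH^k(X)\twoheadrightarrow H^0(\wedge^kT_X).
\end{align*}
\end{definition}

By (\ref{ss:action}), transversality is unaffected if we precompose $\Phi$ with a twist by a line bundle on $X$.

\section{Torsion canonical bundle}\label{sec:cy}

This section contains the positivity argument on which the paper rests.

\begin{proposition}\label{prop:cy}
Let $\Psi:\D(F)\to\D(F')$ be an equivalence, with $\omega_F$ torsion, and let $M$ be an ample line bundle on $F'$. Then $M^t\otimes\Psi(-)$ is transverse for all but finitely many integers $t$.
\end{proposition}

\subsection{}
We first reduce to trivial canonical bundles. Let $u:\tilde F\to F$ and $u':\tilde F'\to F'$ be the canonical covers. By \cite{BM} there is an equivalence $\tilde\Psi$ with $\Psi\circ u_*\cong u'_*\circ\tilde\Psi$. As $u$ is \'etale, the map $s$ of (\ref{ss:morph}) is invertible, and $s^{-1}r$ is pull-back of polyvector fields. This map is injective, respects the HKR decomposition, and intertwines $\Psi$ with $\tilde\Psi$. So the maps $a_k,b_k$ of $\Psi$ are restrictions of those of $\tilde\Psi$, and the same holds after twisting by $M^t$.

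From now on $\omega_F$ and $\omega_{F'}$ are trivial, and $d=\dim F$.

\subsection{}
Choose a volume form $\Omega$ on $F$, and use the volume form $\Psi_*\Omega$ on $F'$. Contraction with $\Omega$ identifies $HH^*(F)$ with $H^*(F,\C)$, taking $H^q(\wedge^pT_F)$ to $H^{d-p,q}$. By (H2), $\Psi$ then becomes $\Psi_*$. We use it to identify everything on $F'$ with the corresponding object on $F$.

An ample line bundle on $F$ defines a Lefschetz triple $(e,h,f)$, which preserves each $HH^k$. Here $e$ is multiplication by the first Chern class, and $h$ acts on $H^q(\wedge^pT_F)$ by $q-p$. In the same way $M$ defines a triple $(e',h',f')$. Let $\tilde\fg$ be the real Lie algebra generated by the two triples, and let $\fg$ be its image in $\End(V)$, where $V=HH^1\oplus HH^2$.

\begin{lemma}\label{lem:weights}
The eigenvalues of $\ad h$ and of $\ad h'$ on $\fg$ lie in $\{-2,0,2\}$.
\end{lemma}

\begin{proof}
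We first check that $\tilde\fg$ acts by derivations of $HH^*$. For $h$ this follows from (H1). The twist by our line bundle acts on $H^*(F,\C)$ by $\exp(e)$ and fixes $\Omega$. So $\exp(e)$ is a unipotent ring automorphism, and $e$ is a derivation. The multiplication tensor is thus a vector killed by $e$ and $h$ in a finite dimensional $\fsl_2$-module, so it is killed by $f$. The same applies to the second triple.

The eigenvalues of $\ad h$ on $\fg$ certainly lie in $\{0,\pm2,\pm4\}$, and they are symmetric about zero. An element of $\fg$ of weight $4$ lifts to an element $x\in\tilde\fg$ of weight $4$. Its action on $V$ is determined by the map $x:H^0(\wedge^2T_F)\to H^2(\cO_F)$.

Let $\pi$ be a nonzero bivector, and choose $m$ with $\pi^m\ne0$ and $\pi^{m+1}=0$. Then
\[ 0=x(\pi^{m+1})=(m+1)\,\pi^m\,x(\pi)\quad\text{in }H^2(F,\wedge^{2m}T_F). \]
By Bochner's principle, $\pi^m$ is parallel for a Ricci-flat K\"ahler metric \cite{Bea}. It therefore embeds $\cO_F$ as a direct summand of $\wedge^{2m}T_F$, and so $x(\pi)=0$. This excludes the weights $\pm4$. The argument for $h'$ is the same.
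\end{proof}

\subsection{}
Let $G\subset\GL(V)$ be the connected real Lie group with Lie algebra $\fg$. Put $J=e-f$ and $J'=e'-f'$, and let $\fk$ and $\fk'$ be their centralizers in $\fg$. Recall that in $\fsl_2(\C)$ both $J$ and $-J$ are conjugate to $ih$.

\begin{lemma}\label{lem:conj}
The algebra $\fg$ is semisimple, and $\fk$, $\fk'$ are the fixed algebras of Cartan involutions. The elements $h$ and $h'$ are conjugate under $G$.
\end{lemma}

\begin{proof}
Consider the sesquilinear form $Q(a,b)=\int_Fa^\vee\,\bar b$, where $a^\vee=i^ja$ for $a\in H^j(F,\C)$. The map $\Psi_*$ is real and preserves $\int a^\vee b$ \cite[Proposition 5.44]{Huy}, so $F$ and $F'$ define the same form. The operators $e$ and $h$ are skew for $Q$, hence so is $f$. The same is true of the second triple, and so of all of $\fg$.

Let $w=\exp(\pi J/2)\in G$. By the Hodge--Riemann relations, a constant multiple of $Q(a,wb)$ is a positive definite Hermitian form on each $HH^k$ (compare \cite[\S1]{LL}). Also $w^2=(-1)^k$ on $HH^k$. For the resulting inner product on $V$, the adjoint of $x\in\fg$ is $-\Ad(w)x$. Thus $\fg$ is closed under adjoints, hence reductive. It is generated by quotients of $\fsl_2(\R)$, hence semisimple, and $\Ad(w)$ is a Cartan involution.

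By Lemma~\ref{lem:weights}, the eigenvalues of $\ad J$ lie in $\{0,\pm2i\}$. So the fixed algebra of $\Ad(w)$ is $\fk$, and $(\ad J)^2=-4$ on the $(-1)$-eigenspace of $\Ad(w)$. The same holds for $J'$.

Cartan involutions are conjugate, so $\Ad(g)\fk'=\fk$ for some $g\in G$. Let $\fs$ be a simple ideal of $\fg$. The components of $J$ and $\Ad(g)J'$ in $\fs$ lie in the centre of $\fk\cap\fs$, which has dimension at most one (see \cite{Kna} for the structure theory used here). By the preceding paragraph they agree up to sign. Projecting the two triples to $\fs$, we conclude that the components of $h$ and $h'$ are conjugate in $\fs\otimes\C$. Hence $h$ and $h'$ are conjugate under the adjoint group of $\fg\otimes\C$.

Both $\ad h$ and $\ad h'$ are diagonalizable over $\R$. So each of $h,h'$ is $G$-conjugate to a point of a fixed closed restricted Weyl chamber. For a compatible ordering of the roots, this chamber lies in a closed Weyl chamber of $\fg\otimes\C$, and there conjugate points are equal.
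\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:cy}]
Write $V_{\ge j}$ for the sum of the eigenspaces of $h$ with eigenvalue at least $j$, and define $V'_{\ge j}$ and $V'_{<j}$ similarly using $h'$. Choose $g\in G$ with $h=\Ad(g)h'$.

Take an Iwasawa decomposition $G=K'AN$ in which $K'$ is connected with Lie algebra $\fk'$ and $h'$ lies in the closed positive chamber. This is possible because the Cartan involution defined by $J'$ sends $h'$ to $-h'$. The group $AN$ preserves each $V'_{\ge j}$. Hence there is $\kappa\in K'$ with $V_{\ge j}=\kappa V'_{\ge j}$ for all $j$.

A computation in $\fsl_2(\C)$ shows that $\Ad(\exp(-ie'))J'$ lies in $ih'+\C f'$. It follows that $\exp(ie')V'_{<j}$ is a sum of eigenspaces of $J'$, and is therefore stable under $\kappa$. Applying $\kappa\exp(ie')$ to the decomposition $V=V'_{\ge j}\oplus V'_{<j}$ gives
\[ V=V_{\ge j}\oplus\exp(ie')V'_{<j}. \]
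Thus $\exp(te')V_{\ge j}$ is complementary to $V'_{<j}$ for all $j$ when $t=-i$. This condition is the non-vanishing of a polynomial in $t$, so it holds for all but finitely many $t$. For an integer $t$, it says that the maps $a_k$ and $b_k$ of $M^t\otimes\Psi(-)$ are bijective.
\end{proof}

\section{The fibration defined by an equivalence}\label{sec:fib}

Let $\Phi:\D(X)\to\D(Y)$ be an equivalence with kernel $\cE$, and let $n=\dim X=\dim Y$. The goal of this section is the following statement.

\begin{proposition}\label{prop:fib}
There are dense open sets $U\subset X$ and $U'\subset Y$, a smooth affine variety $B$, and smooth projective morphisms $f:U\to B$ and $f':U'\to B$ with connected fibres, with the following property. For every $b\in B$, the fibres $i:F\to X$ and $i':F'\to Y$ over $b$ have torsion canonical bundles, and there is an equivalence $\Phi_b:\D(F)\to\D(F')$ with
\[ \Phi\circ i_*\cong i'_*\circ\Phi_b. \]
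\end{proposition}

Both $B$ and the fibres are allowed to be points.

\subsection{}
Let $Z\subset X\times Y$ be the support of $\cE$. Its fibre $Z_x$ is the support of the indecomposable object $\Phi(\cO_x)$, so it is nonempty and connected. The same holds for the fibres $Z_y$, since $\cE$ also defines an equivalence in the opposite direction.

Let $R_m\subset X\times X$ be the closed set of pairs $(x_0,x_m)$ which can be joined by a chain $x_0,y_1,x_1,\dots,y_m,x_m$ with $(x_{j-1},y_j)$ and $(x_j,y_j)$ in $Z$. The fibres $R_m(x)$ are connected and increase with $m$. Their union $[x]$ is the class of $x$ for an equivalence relation. Since $\C$ is uncountable, any irreducible subvariety of $[x]$ lies in some $R_m(x)$.

Fix a countable algebraically closed field $K\subset\C$ over which all these data are defined. Call $x\in X(\C)$ \emph{generic} if it lies on no proper closed subvariety defined over $K$. The group $\Aut(\C/K)$ is transitive on generic points. We write $\tr(z/x)$ for the transcendence degree of $K(x,z)$ over $K(x)$, and $\tr(z)$ for that of $K(z)$ over $K$.

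\begin{lemma}\label{lem:quot}
There is a smooth projective morphism $f:U\to B$ with connected fibres, where $U\subset X$ is dense and open, such that every fibre is a union of classes and the fibre through a generic point is a single class.
\end{lemma}

\begin{proof}
Consider the irreducible closed subvarieties of $X$ that lie in one class and contain a generic point. Let $d$ be their maximal dimension, and call those of dimension $d$ \emph{leaves}. Every generic point lies on a leaf. Fix a generic point $x$.

If $z\in[x]$, the locus of $x$ over $\overline{K(z)}$ lies in $[x]$, so $\tr(x/z)\le d$. Therefore
\[ \tr(z/x)=\tr(x/z)+\tr(z)-n\le d, \]
and equality forces $z$ to be generic. Hence $\dim R_m(x)\le d$ for all $m$. Moreover, any irreducible $d$-dimensional subvariety of $[x]$ is a component of some $R_m(x)$. It is thus defined over $\overline{K(x)}$, and it is a leaf. There are only countably many of these.

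Let $D$ and $D'$ be leaves through $x$, and choose $z\in D$ with $\tr(z/x)=d$. Then $z$ is generic, so $D$ and $D'$ are both defined over $L=\overline{K(x)}\cap\overline{K(z)}$. The points $x$ and $z$ have the same transcendence degree over $L$, and that of $z$ is at least $d$. So the locus of $x$ over $L$ has dimension at least $d$. It lies in $D\cap D'$, and therefore equals both $D$ and $D'$.

Let $b$ be the Chow point of $D$. By the uniqueness just proved, $b$ is rational over $K(x)$. Let $\bar B$ and $\cU$ be the loci of $b$ and of $(b,x)$ over $K$. The projection $p:\cU\to X$ is birational, and the fibre of $\cU$ over $b$ is $D$. By specialization, each cycle in $\bar B$ is supported in a single class, and $z$ lies on the cycle $b'$ whenever $(b',z)\in\cU$.

For $z\in D$, the fibre $p^{-1}(z)$ consists of $d$-cycles supported in $[x]$. It is countable, hence finite. By Zariski's main theorem, $p$ is an isomorphism over a neighborhood of $D$. Restricting $\cU$ to a suitable open set $B\subset\bar B$ gives a proper morphism $f:U\to B$ over $K$, where $U\subset X$ is open and $f^{-1}(b)=D$.

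Every leaf is conjugate to $D$ under $\Aut(\C/K)$, so it is a fibre of $f$. In particular distinct leaves are disjoint. Since $p$ is surjective, $[x]$ is the union of the countably many leaves that it contains. Each component of the connected set $R_m(x)$ lies in one of them, so $R_m(x)\subset D$. Thus $[x]=D$.

Finally, the points of $B$ whose fibres are not stable under $R_1$ form a constructible set, which is defined over $K$ and does not contain $b$. Shrinking $B$ removes this set and makes $f$ smooth.
\end{proof}

\subsection{}
Let $U'\subset Y$ be the image of $Z_U=Z\cap(U\times Y)$. For $y\in U'$, the set $Z_y$ lies in a single fibre of $f$, say the one over $f'(y)$. So the complement of $U'$ is the image of $Z\setminus Z_U$, and $U'$ is open.

The graph of $f'$ is the image of $Z_U$ in $B\times U'$. It is proper and bijective over the normal variety $U'$, so $f'$ is a morphism. The set $Z_U$ is proper over $B$ with connected fibres, and it surjects onto $U'$. Hence $f'$ is proper with connected fibres. We shrink $B$ so that it is smooth and affine and $f'$ is smooth.

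On every curve in $Z$, the pull-backs of $\omega_X$ and $\omega_Y$ have the same degree \cite[Lemma 6.9]{Huy}. Let $x$ be generic. A curve in $[x]$ is dominated by a curve of chains with $x_0=x$, and comparing degrees along the chain shows that $\omega_X$ has degree zero on it. So the fibre $[x]$ has numerically trivial canonical bundle. The same is then true of every fibre of $f$, and such a canonical bundle is torsion \cite{Bea}.

\begin{lemma}\label{lem:rel}
The restriction $\cE_U$ of $\cE$ to $U\times U'$ is the push-forward of an object of $\D(U\times_BU')$.
\end{lemma}

\begin{proof}
The direct image of $\mathcal{H}om(\cE,\cE)$ on $X$ has derived fibres $\Ext^*(\Phi\cO_x,\Phi\cO_x)\cong\wedge^*T_xX$. These have constant dimensions, so its cohomology sheaves are locally free. They vanish in negative degrees, and the one in degree zero is $\cO_X$. It follows that $\cE_U$ has no negative self-extensions, and that $\End(\cE_U)=\cO(U)=R$, where $R=\cO(B)$.

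For $t\in R$, the function $f^*t-f'^*t$ vanishes on the support of $\cE_U$. It therefore acts nilpotently, and hence as zero, since $R$ is reduced. So $S=R\otimes R$ acts on $\cE_U$ through the multiplication map $S\to R$.

Represent $\cE_U$ by a bounded below complex of injectives, and let $A$ be the truncation $\tau^{\le0}$ of its endomorphism dg algebra. Then $A\to R$ is a quasi-isomorphism of dg $S$-algebras, and our complex is a dg module over $\cO_{U\times U'}\otimes_SA$. Since $U\times U'$ is flat over $S$, the map
\[ \cO_{U\times U'}\otimes_SA\to\cO_{U\times U'}\otimes_SR=\cO_{U\times_BU'} \]
is a quasi-isomorphism. Derived extension of scalars along it gives the required object.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:fib}]
Restrict the object of Lemma~\ref{lem:rel} to $F\times F'$, and let $\Phi_b$ be the transform with this kernel. Base change gives $\Phi\circ i_*\cong i'_*\circ\Phi_b$.

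Let $c=\dim B$, and apply \eqref{eq:ss2} to $i'$. Suppose that $\Ext^*_{F'}(A,A')$ is nonzero, with lowest degree $p_0$ and highest degree $p_1$. The corner terms $E_2^{p_0,0}$ and $E_2^{p_1,c}$ survive. So $\Ext^*_Y(i'_*A,i'_*A')$ has lowest degree $p_0$, with the same group there, and highest degree $p_1+c$.

Now take $A=\Phi_b\cO_x$ and $A'=\Phi_b\cO_{x'}$. We find that $\Ext^*(A,A')$ vanishes for $x\ne x'$. For $x=x'$ it lies in degrees $0,\dots,n-c$ and is $\C$ in degree zero. By the Bondal--Orlov criterion \cite[Proposition 7.1]{Huy}, $\Phi_b$ is fully faithful.

If $A'$ is right orthogonal to the image of $\Phi_b$, then $i'_*A'$ is right orthogonal to every $\Phi\cO_x$. This follows from \eqref{eq:ss2} for $x\in F$, and from disjointness of supports for $x\notin F$. So $A'=0$, and $\Phi_b$ is an equivalence. In particular $\omega_{F'}$ is also torsion.
\end{proof}

\section{Transversality}\label{sec:trans}

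We now remove the hypothesis on the canonical bundle from Proposition~\ref{prop:cy}.

\begin{theorem}\label{thm:trans}
Let $\Phi:\D(X)\to\D(Y)$ be an equivalence and $M$ an ample line bundle on $Y$. Then $M^t\otimes\Phi(-)$ is transverse for all but finitely many integers $t$.
\end{theorem}

We keep the notation of Proposition~\ref{prop:fib}. Choose a nonempty finite set $\Sigma\subset B$ such that no nonzero vector field or bivector field on $Y$ vanishes on all the fibres over $\Sigma$. Twisting $\Phi$ by $M^t$ twists $\Phi_b$ by $M^t|_{F'}$. By Proposition~\ref{prop:cy}, it suffices to assume that $\Phi_b$ is transverse for all $b\in\Sigma$, and to prove that $\Phi$ is transverse. Fix $k\in\{1,2\}$.

\subsection{The map $a_k$}
Let $v=\Phi_*^{-1}(1)\in H^*(X,\Q)$. It is a sum of classes of type $(p,p)$. By (H1), a class in $HH^k(Y)$ sends $1$ to its component in $H^k(\cO_Y)$. Thus
\begin{equation}\label{eq:cup}
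\Phi_*(\alpha\cdot v)=a_k(\alpha)\qquad\text{for }\alpha\in H^{0,k}(X),
\end{equation}
and we must show that $\alpha\cup v\ne0$ when $\alpha\ne0$.

Take $b\in\Sigma$. Passing to adjoints gives $i^*\Phi^{-1}\cong\Phi_b^{-1}i'^*$. The normal bundles are trivial, so $i^*$ and $i'^*$ act on cohomology by restriction. Hence $v|_F=(\Phi_b)_*^{-1}(1)$, which is nonzero. By \eqref{eq:cup} for $\Phi_b$, multiplication by $v|_F$ is injective on $H^{0,1}(F)$ and on $H^{0,2}(F)$. Since $v$ is real and multiplication by it preserves $p-q$, it is also injective on $H^1(F,\C)$.

For $j=0,1$, multiplication by $v$ is therefore an injective map of local systems $R^jf_*\C\to\bigoplus_lR^lf_*\C$ on $B$. By Deligne's theorems \cite[\S\S4.1--4.2]{Del}, these local systems are semisimple and the Leray spectral sequence of $f$ degenerates at $E_2$. In particular our injections split, and they remain injective after applying $H^*(B,-)$.

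Let $0\ne\alpha\in H^{0,k}(X)$. Restriction to $U$ is injective on $H^1$, and its kernel on $H^2$ is spanned by divisor classes. So $\alpha|_U\ne0$. Consider its leading term for the Leray filtration, an element of $H^{k-j}(B,R^jf_*\C)$ for some $j$. If $j\le1$, its product with $v$ is nonzero by the preceding paragraph. If $j=2$, the leading term is given by $\alpha|_F\in H^{0,2}(F)$, and again the product is nonzero. Hence $\alpha\cup v\ne0$.

\subsection{The map $b_k$}
Let $0\ne\pi\in H^0(Y,\wedge^kT_Y)$, and choose $b\in\Sigma$ with $\pi|_{F'}\ne0$. Let $q$ be the least integer such that $\pi|_{F'}$ is a section of the image of $\wedge^{k-q}T_{F'}\otimes\wedge^qT_Y|_{F'}$.

\begin{lemma}\label{lem:lead}
The class $r(\pi)\in HH^k(i')$ lies in $W_q$. Its image in $W_q/W_{q-1}$ is represented in \eqref{eq:ss1} by a nonzero element
\[ z'\in H^0(F',\wedge^{k-q}T_{F'})\otimes\wedge^qN'\subset HH^{k-q}(F')\otimes\wedge^qN'. \]
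\end{lemma}

\begin{proof}
The quotient $W_k/W_{k-1}$ embeds in $HH^0(F')\otimes\wedge^kN'=\wedge^kN'$, and it is detected by the action on any skyscraper of $F'$. This settles the case $q=k$.

If $q=0$, then $\pi|_{F'}$ is a polyvector field on $F'$. The normal bundle is trivial, so $\tau_Y$ pulls back to $\tau_{F'}$. By \eqref{eq:todd} and (\ref{ss:morph}) we get $r(\pi)=s(\pi|_{F'})$, and we take $z'=\pi|_{F'}$.

There remains the case $k=2$, $q=1$. The action on skyscrapers shows that $r(\pi)$ lies in $W_1$ and has a nonzero leading term $z'\in HH^1(F')\otimes N'$. We must see that the component of $z'$ in $H^1(\cO_{F'})\otimes N'$ vanishes. By (\ref{ss:action}) and (\ref{ss:ss}), it is enough to show that the action of $\pi$ on $i'_*\cO_{F'}=f'^*\cO_b$ lies in $W_0$.

The second term of \eqref{eq:todd} comes from $H^2(\cO_Y)$, so its action lies in $W_0$. As for the first term, $df'(\pi)$ is the pull-back of a bivector $\pi_B$ on $B$, because $f'$ is smooth and proper with connected fibres. By (\ref{ss:morph}) applied to $f'$, the action of $I(\pi)$ on $f'^*\cO_b$ is, up to sign, the pull-back of the action of $I(\pi_B)$ on $\cO_b$. This action is zero, since $q=1$ implies $\pi_B(b)=0$.
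\end{proof}

By (\ref{ss:ss}), the class $r(\Phi^{-1}\pi)\in HH^k(i)$ lies in $W_q$. It is represented by an element $z$, obtained from $z'$ by applying $\Phi_b^{-1}$ to the first factor and an isomorphism to the second. Since $\Phi_b$ is transverse, $z$ has a nonzero component in $H^0(F,\wedge^{k-q}T_F)\otimes\wedge^qN$.

So there is a point $x\in F$ such that $z$ has nonzero image in the spectral sequence \eqref{eq:ss2} of $\cO_x$. That sequence degenerates, so $\Phi^{-1}\pi$ acts nontrivially on $\cO_x$. By (\ref{ss:action}) we have $b_k(\pi)\ne0$. This proves Theorem~\ref{thm:trans}.\qed

\section{Invariance of the decomposition and of deformations}\label{sec:inv}

Transversality says that two flags are opposite. In this section we turn that into a conjugacy of gradings.

\subsection{}
For a cocharacter $\lambda:\C^*\to\GL(V)$, let $V_{\lambda\ge j}$ and $V_{\lambda<j}$ denote the sums of the weight spaces in the indicated ranges.

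\begin{lemma}\label{lem:tori}
\begin{itemize}
\item[a.] Two cocharacters of a linear algebraic group which agree modulo a normal unipotent subgroup are conjugate.
\item[b.] Let $\lambda,\mu$ be cocharacters of $\GL(V)$ such that, for all $j$,
\[ V=V_{\lambda\ge j}\oplus V_{\mu<j}=V_{\mu\ge j}\oplus V_{\lambda<j}. \]
Then $\lambda$ and $\mu$ are conjugate in the group $H$ generated by their images.
\end{itemize}
\end{lemma}

\begin{proof}
a. Let $R$ be the unipotent subgroup and $\lambda$ one of the cocharacters. The two images are maximal tori of the connected solvable group $R\cdot\lambda(\C^*)$, so they are conjugate under $R$. A torus injects into the quotient by $R$, so after this conjugation the cocharacters coincide.

b. The group $H$ is generated by closed connected subgroups, so it is closed and connected. Let $V'\subset V$ be $H$-stable. It is graded for both cocharacters. The first decomposition gives $\dim V'_{\lambda\ge j}\le\dim V'_{\mu\ge j}$, and the second gives the reverse inequality. So the hypothesis holds for $V'$, and hence for every subquotient of $V$. By part a we may replace $V$ by its semisimplification, and so assume that $H$ is reductive.

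The stabilizers in $H$ of the flags $(V_{\lambda\ge j})$ and $(V_{\mu<j})$ are parabolic subgroups, so they contain a common maximal torus. Conjugate $\lambda$ and $\mu$ into this torus, each within its own parabolic. This does not change the two flags. If a common eigenvector has weights $(l,m)$, then for each $j$ exactly one of the inequalities $l\ge j$ and $m<j$ holds. Hence $l=m$, and the two cocharacters are now equal.
\end{proof}

\begin{theorem}\label{thm:main}
Let $X$ and $Y$ be derived equivalent smooth projective complex varieties. There exist an isomorphism of graded rings $\Theta:HH^*(X)\to HH^*(Y)$ and a compatible isomorphism of graded modules $\Theta:HH_*(X)\to HH_*(Y)$ such that:
\begin{itemize}
\item[a.] $\Theta$ is an isometry for the Mukai pairings;
\item[b.] $\Theta\bigl(H^q(X,\wedge^pT_X)\bigr)=H^q(Y,\wedge^pT_Y)$ whenever $p+q\le2$;
\item[c.] on $HH^*$, $\Theta$ is induced by an $L_\infty$-quasi-isomorphism $\PV_X\to\PV_Y$.
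\end{itemize}
\end{theorem}

\begin{proof}
Start with any equivalence $\Phi$, and with ample line bundles $L$ on $X$ and $M$ on $Y$. Replace $\Phi$ by $M^m\otimes\Phi(L^{-m}\otimes-)$ with $m\gg0$. By Theorem~\ref{thm:trans} and the remark after the definition of transversality, both $\Phi$ and $\Phi^{-1}$ are now transverse. Comparing dimensions, we see that all their maps $a_k$ and $b_k$ are bijective.

For $t\in\C^*$, let $\lambda_X(t)$ act on $H^q(\wedge^pT_X)$ by $t^{-p}$ and on $H^{p,q}(X)$ by $t^p$. Put $\lambda=\lambda_X$ and $\mu=\Phi^{-1}\lambda_Y\Phi$, acting on both $HH^*(X)$ and $HH_*(X)$. The bijectivity just noted is the hypothesis of Lemma~\ref{lem:tori}b for $V=HH^1(X)\oplus HH^2(X)$. So there is a product
\[ g=\lambda(t_1)\mu(t_2)\lambda(t_3)\cdots\lambda(t_l) \]
with $g\lambda g^{-1}=\mu$ on $V$. Changing $t_l$ does not affect this identity, so we may assume that $t_1\cdots t_l=1$.

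Set $\Theta=\Phi\circ g$. By (H1) and (H2), each factor respects the gradings, the product and the module structure. On $V$ we have $\Theta\lambda_X=\lambda_Y\Theta$, which proves b.

The operator $t\lambda_X(t)$ on $HH^*(X)$ is induced by the dg Lie automorphism of $\PV_X$ which multiplies $p$-vectors by $t^{1-p}$. By (H4), $t\mu(t)$ is also induced by an $L_\infty$-quasi-isomorphism. Since $t_1\cdots t_l=1$, the map $g$ is a product of such operators. This proves c.

For a, consider the pairings
\[ \langle x,y\rangle_s=\int_X\varepsilon(x)\,y\,e^{sc_1(X)/2},\qquad s\in\C. \]
By (H3), the Mukai pairing is the one with $s=1$. Equivalences commute with Serre functors, so $\Phi_*$ commutes with multiplication by $c_1$. It therefore preserves all these pairings. With $n=\dim X$ we have
\[ \langle\lambda(t)x,\lambda(t)y\rangle_{ts}=t^n\langle x,y\rangle_s, \]
and the same identity then holds for $\mu$. As $t_1\cdots t_l=1$, the map $g$ is an isometry.
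\end{proof}

\subsection{}
The classical deformations of $X$ form the fixed locus of $\C^*$ in a larger deformation space. This is how we recover them.

\begin{theorem}\label{thm:def}
If $X$ and $Y$ are derived equivalent smooth projective complex varieties, then their Kuranishi spaces are isomorphic as germs of analytic spaces.
\end{theorem}

\begin{proof}
Give $p$-vectors the weight $p-1$. This is a grading of the dg Lie algebra $\PV_X$, and its part of weight zero is the Kodaira--Spencer algebra $A^{0,*}(T_X)$. Homotopy transfer, carried out compatibly with weights, gives a minimal $L_\infty$-structure on $HH^*(X)[1]$.

The Maurer--Cartan equation of this structure defines a $\C^*$-stable formal subscheme of $HH^2(X)$, with tangent space $HH^2(X)$. Let $(R_X,\mathfrak m)$ be its complete local ring, and let $S_X$ be the quotient of $R_X$ by the coordinates of nonzero weight. Then $S_X$ is the ring of the fixed subscheme, which is cut out in $H^1(T_X)$ by the Maurer--Cartan equation of the minimal model of $A^{0,*}(T_X)$. So $S_X$ is the completed local ring of the Kuranishi space \cite{GM}.

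By Theorem~\ref{thm:main}c, $\Theta$ is the linear term of an isomorphism of minimal $L_\infty$-algebras. This gives an isomorphism $R_X\cong R_Y$, and hence two actions of $\C^*$ on $R_X$. By Theorem~\ref{thm:main}b they agree on $\mathfrak m/\mathfrak m^2$. For each $l\ge2$, the kernel of
\[ \Aut(R_X/\mathfrak m^l)\to\GL(\mathfrak m/\mathfrak m^2) \]
is unipotent. By Lemma~\ref{lem:tori}a, the two actions on $R_X/\mathfrak m^l$ are conjugate. Passing to fixed subschemes gives $S_X/\mathfrak m^l\cong S_Y/\mathfrak m^l$ for all $l$.

The sets of these isomorphisms form an inverse system of torsors under the algebraic groups $\Aut(S_X/\mathfrak m^l)$. Descending chains of closed subgroups stabilize, so the system satisfies the Mittag-Leffler condition and has nonempty limit. Thus $S_X\cong S_Y$. Finally, formally isomorphic analytic germs are isomorphic \cite{Art}.
\end{proof}

\begin{corollary}\label{cor:poisson}
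The numbers $h^2(\cO_X)$, $h^1(T_X)$ and $h^0(\wedge^2T_X)$ are derived invariants. If $X$ and $Y$ are derived equivalent, there is a linear isomorphism $H^0(\wedge^2T_X)\cong H^0(\wedge^2T_Y)$ which preserves generic rank and identifies the schemes of Poisson structures.
\end{corollary}

\begin{proof}
The first assertion follows from Theorem~\ref{thm:main}b. For the second, restrict $\Theta$ to bivectors. It preserves the Schouten bracket by part c, and hence the equation $[\pi,\pi]=0$. It preserves products, and hence the largest $m$ with $\pi^m\ne0$.
\end{proof}

\appendix

\section{Hochschild cochains}\label{app}

We explain how (H4) follows from the literature, where two different models of Hochschild cochains are used.

\subsection{}
By Kontsevich's formality theorem, in the global form of \cite{CV}, the sheaves of polyvector fields and of polydifferential operators $D_{\rm poly}$ on $X$ are isomorphic in the homotopy category of sheaves of dg Lie algebras. The induced map on hypercohomology is the corrected HKR map of (\ref{ss:facts}). It does not matter here whether one uses the Todd class or the modified Todd class, since $c_1$ acts trivially. Thus $\PV_X$ is a model for $R\Gamma(X,D_{\rm poly})$.

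On the other hand, let $C(\mathcal A)$ denote the Hochschild dg Lie algebra of a dg category $\mathcal A$. By Keller's theorem (\cite{Kel}; see also \cite{LV}), a bimodule inducing a derived equivalence induces an isomorphism of these dg Lie algebras in the homotopy category. On cohomology it is conjugation by the bimodule. For the dg enhancement of $\D(X)$, bimodules are kernels \cite{Toe}, so this is the map of (H2).

\subsection{}
It remains to compare the two models. Fix a finite affine cover $(U_j)$ of $X$. Let $\fu$ be the linear category whose objects are the affine open sets contained in some $U_j$, with $\fu(V,V')=\cO(V)$ if $V\subset V'$ and zero otherwise. Lowen and Van den Bergh \cite[\S\S6--7]{LV} identify $C(\fu)$, as a dg Lie algebra up to homotopy, with the Hochschild complex of the enhancement of $\D(X)$.

For an intersection $U$ of members of the cover, let $\fu_U$ be the full subcategory of objects contained in $U$. Since $U$ is affine, restriction to the single object $U$ is a quasi-isomorphism $C(\fu_U)\to C(\cO(U))$ \cite{LV}. A polydifferential operator on $U$ defines a cochain of $\fu_U$: on a chain $V_0\subset\dots\subset V_m$, restrict all arguments to $V_0$ and apply the operator. This gives maps of dg Lie algebras
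\[ D_{\rm poly}(U)\to C(\fu_U), \]
compatible with restriction. They are quasi-isomorphisms by the affine HKR theorem.

Finally, $C(\fu)$ is the homotopy limit of the $C(\fu_U)$ over the cover. Indeed, the contribution of a chain $V_0\subset\dots\subset V_m$ to the \v Cech complex is a cochain complex of the nonempty simplex $\{j:V_m\subset U_j\}$. Therefore
\[ C(\fu)\simeq R\Gamma(X,D_{\rm poly}) \]
as dg Lie algebras. Over each $U$, and compatibly with restriction, this comparison is the one furnished by the bar resolution. So it respects the identifications of both cohomologies with $\Ext^*_{X\times X}(\cO_\Delta,\cO_\Delta)$, and (H4) follows.

\end{document}
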